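# Affine structures on products with tori.

Claude

*Autonomous unpublished manuscript*

**Introduction.**

Let $A$ be a connected group of real diagonal $n\times n$ matrices. Suppose that a closed manifold $N$, of dimension $n-\dim A$, is immersed in $\mathbf R^n$ transversally to the orbits of $A$. Then the action map $N\times A\to\mathbf R^n$ is a local diffeomorphism. Dividing by a lattice in $A$, we get an atlas with affine transition maps on the product of $N$ and a torus. Such an atlas is called an affine structure.

One does not expect many manifolds $N$ to occur in this way. A transversal maps to the orbit space by a local diffeomorphism, and there is no h-principle for local diffeomorphisms defined on closed manifolds. If the orbit space is a connected Hausdorff manifold, then $N$ has to be one of its coverings.

Orbit spaces need not be Hausdorff, however. Write $\mathbf R^{2m}$ as a product of $m$ planes. Let $A$ be generated by the homotheties of the individual planes and by one more flow, which is hyperbolic in every plane. After we delete the origin of each plane and divide by the homotheties, we are left with an $m$-torus and the vector field
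$$Y=\sum_{i=1}^m\sin(2\pi x_i)\,\partial_i .$$
The invariant manifolds of the zeros of $Y$ form cubical grids in the universal cover $\mathbf R^m$. Any closed co-oriented hypersurface immersed in $\mathbf R^m$ can be enlarged and then bent into a staircase which follows the grid and is transverse to $Y$ (Theorem 2.4). Thus, a single group $A$ serves all these hypersurfaces.

The main result of the paper is Theorem 4.1:

*If $N$ is a closed $d$-manifold and $TN\oplus\mathbf R$ is a sum of line bundles, then $N\times T^{d+2}$ has an affine structure and $N\times T^{d+1}$ has a real projective structure.*

The assumption holds for all stably parallelizable manifolds and for all 3-manifolds. The theorem solves the stable existence problem for affine structures in the simply connected case: a closed simply connected manifold becomes affine after multiplication by a torus if and only if it is stably parallelizable (Corollary 5.1).

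It also shows that the topology of closed affine manifolds can be arbitrarily complicated. For every finitely presented group $Q$, the group $Q\times\mathbf Z^6$ is the fundamental group of a closed affine 10-manifold (Corollary 5.2). Every finite complex is a retract of a closed affine manifold (Corollary 5.3). There are closed affine manifolds with the same holonomy group which are homeomorphic but not diffeomorphic (Corollary 5.4).

The same transversals have two further uses. Theorem 6.1 provides, for each $d$, a closed manifold $S$ such that $N\times S$ is a complex manifold, even a complex affine one, for every closed stably parallelizable $d$-manifold $N$. Theorem 7.2 provides totally hyperbolic actions of $\mathbf R^d$ on all the manifolds of Theorem 4.1. Zung and Minh [ZM] constructed such actions on closed surfaces and left open which manifolds of higher dimension carry them. In dimension three the answer is that all closed manifolds do.

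To decide which closed manifolds are affine is an old problem (see [Go], [Yau]). The tangent bundle has to be flat. For the manifold itself, with no torus factor, there are further obstructions ([Sm]), and obstructions are known for projective structures as well ([CG]). Benzécri [Benz] showed that an orientable surface of genus at least two is not affine, although its product with a circle is.

Closed affine manifolds with abelian or nilpotent holonomy were studied in [FGH] and [Ben], and examples with complicated developing maps were given in [ST]. As far as we know, it was open whether every finitely presented group embeds in the fundamental group of a closed affine manifold. The closest result of this kind is due to Kapovich [Ka]. It concerns a different geometry and a different stabilization: every closed spin 4-manifold is a connected summand of a conformally flat manifold.

The use of closed transversals to diagonal linear actions is not new. It is the basis of the construction of complex manifolds by López de Medrano and Verjovsky [LV] and by Meersseman [Me]. Their transversals come from intersections of quadrics, whose topology is governed by convex polytopes ([BM]). Our staircase is an explicit version of the boundary of an attracting neighbourhood in the sense of Conley [Con]. The number fields in Section 6 are used in the same way as by Oeljeklaus and Toma [OT].

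We do not know the smallest possible dimension of the torus in Theorem 4.1. Nor do we know whether every closed manifold with stably flat tangent bundle becomes affine after multiplication by a torus.

The paper has three parts.

Part I constructs the transversals. Section 1 contains a calculation in $\mathbf R^m$, and Section 2 applies it along a hypersurface.

Part II deals with affine structures. In Section 3 we describe the groups $A$, in Section 4 we prove the main theorem, and in Section 5 we draw the topological consequences.

Part III contains the two other applications: complex structures in Section 6, and actions of $\mathbf R^d$ in Section 7.

All manifolds and maps are smooth unless stated otherwise. We write $T^k$ for the $k$-torus. In a sum of bundles, $\mathbf R$ stands for the trivial line bundle.

## I. Transversals.

### 1. Cubical vector fields.

We use the norm $|x|=\max_i|x_i|$ on $\mathbf R^m$, and we denote the standard basis by $(e_1,\dots,e_m)$.

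**Definition 1.1.**
A vector field $Y=\sum_iY_i\partial_i$ on $\mathbf R^m$ is *cubical* if it is invariant under translations by $2\mathbf Z^m$ and if, for every $i$,
$$Y_i(x)>0\ \text{ when }\ x_i\in\tfrac14+\mathbf Z,\qquad Y_i(x)<0\ \text{ when }\ x_i\in\tfrac34+\mathbf Z .$$

The basic example is $\sum_i\sin(2\pi x_i)\partial_i$. By compactness, being cubical is a $C^0$-open condition on $2\mathbf Z^m$-invariant vector fields.

Next we fix a partition of unity. Let $E(t)=\exp(-1/t)$ for $t>0$ and $E(t)=0$ for $t\le0$. We put
$$\psi(t)=\frac{E(\frac34-|t|)}{E(\frac34-|t|)+E(|t|-\frac14)} .$$
This function is smooth and even. It equals $1$ on $[-\frac14,\frac14]$, is positive exactly on $(-\frac34,\frac34)$, and is non-increasing on $[0,\infty)$. Moreover,
$$\psi(t)+\psi(t-1)=1\quad\text{for }t\in[0,1],\tag{1.1}$$
$$\psi'(t)/\psi(t)\to\mp\infty\quad\text{as }t\to\pm\tfrac34,\ |t|<\tfrac34.\tag{1.2}$$
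For $z\in\mathbf Z^m$ let $\Psi_z(x)=\prod_i\psi(x_i-z_i)$. By (1.1) we have $\sum_z\Psi_z=1$.

**Lemma 1.2.**
*Let $Y$ be a cubical vector field. There exists $\delta\in(0,1)$ such that $(Y\Psi_z)(x)>0$ whenever $0<\Psi_z(x)\le\delta$.*

Proof. By periodicity there are only finitely many $z$ to consider, so we fix one. On the open cube $|x-z|<\frac34$ we have
$$\frac{(Y\Psi_z)(x)}{\Psi_z(x)}=\sum_{i=1}^m Y_i(x)\,\frac{\psi'(x_i-z_i)}{\psi(x_i-z_i)} .\tag{1.3}$$
Near the face $x_i-z_i=\frac34$ of this cube, the function $Y_i$ is bounded above by a negative constant. Near the face $x_i-z_i=-\frac34$ it is bounded below by a positive constant. By (1.2), the $i$-th summand of (1.3) tends to $+\infty$, uniformly in the other coordinates, as $|x_i-z_i|\to\frac34$. In particular, each summand is bounded below on the whole cube.

If $\Psi_z(x)\le\delta$, then $\psi(x_i-z_i)\le\delta^{1/m}$ for some $i$. For small $\delta$ this forces $|x_i-z_i|$ to be so close to $\frac34$ that the sum (1.3) is positive. ⋄

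For a function $s\colon\mathbf Z^m\to\{0,1\}$ we put
$$F_s=\sum_z s(z)\Psi_z .$$
The germ of $F_s$ at $x$ depends only on the values $s(z)$ with $|z-x|<1$.

**Lemma 1.3.**
*Let $Y$ and $\delta$ be as in Lemma 1.2, and let $x\in\mathbf R^m$.*

*a) If $0<F_s(x)\le\delta$, then $(YF_s)(x)>0$.*

*b) Suppose that $s(z)\le s(z+e_i)$ whenever both $z$ and $z+e_i$ are within distance $1$ of $x$. Then $\partial_iF_s(x)\ge0$. The same holds with both inequalities reversed.*

Proof. a) Let $s(z)=1$. Then $\Psi_z(x)\le\delta$. If $\Psi_z(x)=0$, then $x$ is a minimum of $\Psi_z$, so that $(Y\Psi_z)(x)=0$. Otherwise $(Y\Psi_z)(x)>0$ by Lemma 1.2. The second case occurs at least once, because $F_s(x)>0$.

b) Choose an integer $n$ with $n\le x_i\le n+1$. Differentiating (1.1) we get
$$\partial_iF_s(x)=\sum_{z:\ z_i=n}\bigl(s(z)-s(z+e_i)\bigr)\,\psi'(x_i-n)\prod_{l\ne i}\psi(x_l-z_l).$$
In each non-zero summand both $z$ and $z+e_i$ are within distance $1$ of $x$. Since $\psi'(x_i-n)\le0$, the claim follows. ⋄

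### 2. Staircase hypersurfaces.

From now on $N$ is a closed connected manifold of dimension $d$, and $m=d+1$.

**Definition 2.1.**
The manifold $N$ is *split* if $TN\oplus\mathbf R$ is isomorphic to a direct sum of $m$ real line bundles.

**Fact 2.2.**
*If $N$ is stably parallelizable, then $TN\oplus\mathbf R$ is trivial, so that $N$ is split. All closed surfaces and all closed 3-manifolds are split.*

Proof. Over a $d$-dimensional complex, stably isomorphic bundles of rank $d+1$ are isomorphic. This gives the first claim.

Over a complex of dimension at most three, the stable class of a bundle is determined by $w_1$ and $w_2$. For a closed manifold of dimension two or three, Wu's formula gives $w_2=w_1^2$. Hence $TN$ is stably isomorphic to $L\oplus L\oplus L$, where $L$ is the orientation line bundle. ⋄

Let the group $D=\{\pm1\}^m$ act on $\mathbf R^m$ by changing the signs of coordinates. A splitting $TN\oplus\mathbf R\simeq L_1\oplus\dots\oplus L_m$ determines a principal $D$-covering $\widehat N\to N$, possibly disconnected, such that $\widehat N\times_D\mathbf R^m\simeq TN\oplus\mathbf R$. We let $D$ act on $\widehat N\times\mathbf R$ through the first factor.

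For stably parallelizable $N$ we replace $D$ by the trivial group and put $\widehat N=N$. A reader interested only in that case may ignore all references to $D$.

**Fact 2.3.**
*If $N$ is split, then there exists a $D$-equivariant local diffeomorphism $j\colon\widehat N\times\mathbf R\to\mathbf R^m$.*

Proof. We use the following theorem of Gromov and Phillips ([Ph]). Let $U$ be a manifold without compact components, and let $W$ be a manifold with a foliation whose normal bundle is $\nu$. If a map $g\colon U\to W$ admits a bundle epimorphism $TU\to g^*\nu$, then $g$ is homotopic to a map transverse to the foliation.

Take $U=N\times\mathbf R$ and $W=\widehat N\times_D\mathbf R^m$, with the horizontal foliation. Let $g$ be the projection to $N$ followed by the zero section. Then $g^*\nu\simeq TU$, so that $g$ is homotopic to a transverse map $g'$. By homotopy lifting, $g'$ lifts to a $D$-map $\widehat N\times\mathbf R\to\widehat N\times\mathbf R^m$. We define $j$ as the second component of this lift. It is a submersion between manifolds of the same dimension. ⋄

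(For trivial $D$ this is Hirsch's immersion theorem [Hi].)

**Theorem 2.4.**
*Let $N$ be split, and let $Y$ be a cubical vector field on $\mathbf R^m$. Then there exists a $D$-equivariant immersion $f\colon\widehat N\to\mathbf R^m$ such that*
$$\mathbf R^m=f_*(T_p\widehat N)\oplus\mathbf R\,Y(f(p))\qquad\text{for all }p\in\widehat N .$$

Proof. We will find a hypersurface in $C=\widehat N\times[-1,1]$ which is transverse to two vector fields. One of them is the pull-back of $Y$. The other one runs from the bottom of $C$ to the top, and identifies the hypersurface with $\widehat N$.

**The auxiliary vector field.** Let $j$ be as in Fact 2.3, and let $r\colon\widehat N\times\mathbf R\to\mathbf R$ be the projection. We pull the fields $\partial_i$ back by $j$, keeping their names. Choose $c>0$ such that $\max_i|\partial_ir|>c$ everywhere on $C$. Choose a smooth odd function $\chi$ which vanishes on $[-c,c]$ and is positive on $(c,\infty)$. We put
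$$Z=\sum_i\chi(\partial_ir)\,\partial_i .$$
Then $Zr>0$ on $C$. The field $Z$ is $D$-invariant, because $\chi$ is odd.

Since $C$ is compact, for small $\eta>0$ every $p\in C$ has a unique neighbourhood $B_p$ which $j$ maps diffeomorphically onto the cube $|x-j(p)|<\eta$. We take $\eta$ so small that, for all $p\in C$ and $q\in B_p$,
$$|r(q)-r(p)|<1,\qquad|\partial_ir(q)-\partial_ir(p)|<c\quad(i=1,\dots,m).$$
Then the following holds.

$(*)$ If the $i$-th component of $Z$ at $p\in C$ is non-zero, then $\partial_ir$ has the sign of that component throughout $B_p$.

Now we replace $j$ by $(2/\eta)j$, leaving $Z$ and the sets $B_p$ unchanged. The fields $\partial_i$ get multiplied by a positive constant, so $(*)$ remains true. Each $B_p$ is now mapped onto the cube $|x-j(p)|<2$. We pull $Y$ back by the new $j$, again keeping its name.

**The staircase function.** For $p\in C$ define $s_p\colon\mathbf Z^m\to\{0,1\}$ by declaring that $s_p(z)=1$ if and only if $z=j(q)$ for some $q\in B_p$ with $r(q)>0$. We put
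$$F(p)=F_{s_p}(j(p)).$$

Suppose that $p'\in C\cap B_p$ and $|j(p')-j(p)|<1$. The inverses of $j|_{B_p}$ and $j|_{B_{p'}}$ agree at $j(p')$. Hence they agree on the intersection of their domains, which is convex. It follows that $s_p$ and $s_{p'}$ agree at all lattice points within distance $1$ of $j(p')$. Therefore
$$F=F_{s_p}\circ j\quad\text{near }p,\tag{2.1}$$
and $F$ is smooth. It is $D$-invariant, because $r$ is invariant and $\psi$ is even.

If $r(p)=-1$, then $r<0$ on $B_p$. If $r(p)=1$, then $r>0$ on $B_p$. Thus
$$F=0\ \text{ on }\widehat N\times\{-1\},\qquad F=1\ \text{ on }\widehat N\times\{1\}.\tag{2.2}$$
By (2.1) and Lemma 1.3 (a),
$$YF>0\quad\text{on }\{0<F\le\delta\}.\tag{2.3}$$

Suppose that the $i$-th component of $Z$ at $p$ is positive. By $(*)$, the function $r$ increases along all lines in $B_p$ parallel to $e_i$. So $s_p$ satisfies the assumption of Lemma 1.3 (b) at $j(p)$, and $\partial_iF(p)\ge0$. Likewise, $\partial_iF(p)\le0$ if that component is negative. Consequently,
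$$ZF\ge0\quad\text{on }C.\tag{2.4}$$

**The hypersurface.** For $\epsilon\in(0,\delta/4)$ we put
$$G=F+\epsilon r,\qquad H=\{p\in C\mid G(p)=\delta/2\}.$$
The set $H$ is contained in the compact set $\{\delta/4\le F\le3\delta/4\}$, which does not depend on $\epsilon$. By (2.3), we may choose $\epsilon$ so small that $YG>0$ on $H$. Then $H$ is a hypersurface transverse to $Y$.

By (2.4) we have $ZG\ge\epsilon Zr>0$ on $C$. By (2.2) we have $G<\delta/2$ on the bottom of $C$ and $G>\delta/2$ on the top. Since $Zr$ has a positive lower bound on $C$, every trajectory of $Z$ in $C$ runs from the bottom to the top. It follows that each trajectory meets $H$ exactly once, and does so transversally.

Following the trajectories gives a $D$-equivariant diffeomorphism $\widehat N\to H$. We define $f$ as the composition of this diffeomorphism with $j$. ⋄

## II. Affine structures.

### 3. Groups of diagonal matrices.

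Let $V=(\mathbf R^2)^m$, and let $\mathfrak d\simeq\mathbf R^{2m}$ be the space of diagonal endomorphisms of $V$. Let $\mathbf T\subset V$ be the product of the $m$ unit circles. It is covered by the map
$$\iota\colon\mathbf R^m\to\mathbf T,\qquad\iota(x)=(\cos\pi x_1,\sin\pi x_1,\dots,\cos\pi x_m,\sin\pi x_m).$$
The deck group is $2\mathbf Z^m$. We let the $i$-th generator of $D$ act on $V$ by changing the sign of the second coordinate in the $i$-th plane. This action commutes with $\mathfrak d$, and $\iota$ is $D$-equivariant.

**Definition 3.1.**
An $(m+1)$-dimensional subspace $\mathfrak a\subseteq\mathfrak d$ is *good* if it has a decomposition $\mathfrak a=\mathfrak a_0\oplus\mathbf Rb$ with the following two properties.

1) For every $v\in\mathbf T$ we have $V=T_v\mathbf T\oplus\mathfrak a_0v$.

2) The vector field $Y$ on $\mathbf R^m$ defined by
$$\iota_*Y(x)\equiv b\,\iota(x)\pmod{\mathfrak a_0\,\iota(x)}\tag{3.1}$$
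is cubical.

The first property ensures that (3.1) defines a smooth $2\mathbf Z^m$-invariant vector field.

**Fact 3.2.**
*Good subspaces form an open subset of the Grassmannian. There is a good subspace which contains the identity matrix.*

Proof. Since $\mathbf T$ is compact, the first property persists under small changes of $\mathfrak a_0$. The field $Y$ depends continuously on $(\mathfrak a_0,b)$, so the second property persists as well.

For the example, let $\mathfrak a_0$ be spanned by the projections of $V$ onto the $m$ planes. Then $\mathfrak a_0$ contains the identity, and $\mathfrak a_0v$ is the normal space to $\mathbf T$ at $v$. Let $b$ act on each plane as $\mathrm{diag}(-\pi,\pi)$. At the point $(\cos\theta,\sin\theta)$, the angular component of the corresponding vector field is $\pi\sin2\theta$. Substituting $\theta=\pi x_i$ we get $Y=\sum_i\sin(2\pi x_i)\partial_i$. ⋄

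**Lemma 3.3.**
*Let $N$ be split and let $\mathfrak a$ be good. Then there exists a $D$-equivariant map $u\colon\widehat N\to V$ such that*
$$\mathrm{dev}\colon\widehat N\times\mathfrak a\to V,\qquad\mathrm{dev}(p,a)=\exp(a)\,u(p)$$
*is a local diffeomorphism. Its image does not contain $0$.*

Proof. Apply Theorem 2.4 to the field $Y$ given by (3.1), and put $u=\iota\circ f$. Let $v=u(p)$. The image of the differential of $\mathrm{dev}$ at $(p,0)$ is
$$\iota_*f_*(T_p\widehat N)+\mathbf R\,bv+\mathfrak a_0v=\iota_*\bigl(f_*(T_p\widehat N)+\mathbf R\,Y(f(p))\bigr)+\mathfrak a_0v=T_v\mathbf T+\mathfrak a_0v=V .$$
The source has dimension $d+(m+1)=2m$, so this differential is an isomorphism. The same is then true at every point, because
$$\mathrm{dev}(p,a+a')=\exp(a')\,\mathrm{dev}(p,a).\tag{3.2}$$
The last claim holds because $0\notin\mathbf T$. ⋄

### 4. The main theorem.

We use the standard description of geometric structures by developing maps (see [Go]). Suppose that a group $\Gamma$ acts freely and properly discontinuously on a manifold $P$. Suppose also that a local diffeomorphism $P\to\mathbf R^n$ is equivariant with respect to a homomorphism from $\Gamma$ to the affine group. Then its restrictions to small open sets define an affine atlas on $P/\Gamma$. The same applies to real projective and to complex affine structures.

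**Theorem 4.1.**
*Let $N$ be a closed connected $d$-manifold such that $TN\oplus\mathbf R$ is a sum of line bundles.*

*a) The manifold $N\times T^{d+2}$ has an affine structure whose holonomy consists of diagonal matrices.*

*b) The manifold $N\times T^{d+1}$ has a real projective structure.*

*Both structures are compatible with the product smooth structure. For stably parallelizable $N$ the holonomy group in (a) is isomorphic to $\mathbf Z^{d+2}$ and depends only on $d$.*

Proof. Let $\mathfrak a$ be a good subspace containing the identity matrix $I$, and let $\mathrm{dev}$ be as in Lemma 3.3.

a) Choose a lattice $\Lambda\subset\mathfrak a$, independently of $N$. The group $D\times\Lambda$ acts freely and properly discontinuously on $\widehat N\times\mathfrak a$. The quotient is
$$N\times(\mathfrak a/\Lambda)=N\times T^{d+2}.$$
By (3.2), and because $D$ commutes with $\mathfrak a$, the map $\mathrm{dev}$ is equivariant with respect to the homomorphism $(\sigma,\lambda)\mapsto\sigma\exp(\lambda)$. This defines the affine structure. For stably parallelizable $N$ the group $D$ is trivial, and the holonomy group is $\exp(\Lambda)$.

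b) Write $\mathfrak a=\mathfrak a_1\oplus\mathbf RI$, so that $\dim\mathfrak a_1=d+1$. The differential of $\mathrm{dev}$ maps the direction of $I$ to the radial direction in $V\setminus\{0\}$. Therefore the map
$$\widehat N\times\mathfrak a_1\to\mathbf P(V),\qquad(p,a)\mapsto[\mathrm{dev}(p,a)]$$
is a local diffeomorphism. We divide by $D$ and by a lattice in $\mathfrak a_1$, as before. ⋄

**Remark 4.2.**
Suppose only that $TN\oplus\mathbf R^{k+1}$ is a sum of line bundles, for some $k\ge0$. Then $N\times T^k$ is split. Hence $N\times T^{d+2k+2}$ is affine.

### 5. Topological consequences.

**Corollary 5.1.**
*For a closed simply connected $d$-manifold $N$ the following conditions are equivalent.*

*a) $N$ is stably parallelizable.*

*b) $N\times T^{d+2}$ has an affine structure.*

*c) $N\times X$ has an affine structure for some non-empty manifold $X$.*

Proof. By Theorem 4.1, (a) implies (b). Clearly, (b) implies (c). If $N\times X$ is affine, then its tangent bundle is flat. The restriction of that bundle to $N\times\{x\}$ is $TN\oplus\mathbf R^{\dim X}$. A flat bundle over a simply connected manifold is trivial, which gives (a). ⋄

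**Corollary 5.2.**
*For every finitely presented group $Q$ there is a closed affine 10-manifold with fundamental group $Q\times\mathbf Z^6$. There is also a closed real projective 9-manifold with fundamental group $Q\times\mathbf Z^5$.*

Proof. Embed a finite 2-complex with fundamental group $Q$ in $\mathbf R^5$. Let $N$ be the boundary of a smooth regular neighbourhood of it. The complex has codimension three, so that $\pi_1N\simeq Q$ by general position. Being a two-sided hypersurface in $\mathbf R^5$, the manifold $N$ is stably parallelizable. Apply Theorem 4.1 with $d=4$. ⋄

In particular, the fundamental group of a closed affine manifold need not be residually finite, and its word problem may be unsolvable.

**Corollary 5.3.**
*Every finite connected simplicial complex $K$ of dimension $k$ is a topological retract of a closed affine manifold of dimension $4k+4$.*

Proof. Embed $K$ in $\mathbf R^{2k+1}$. Choose a compact connected neighbourhood $W$ of $K$ which has smooth boundary and retracts onto $K$. Let $N$ be the double of $W$. It is stably parallelizable, since it is obtained by smoothing the boundary of $W\times[0,1]\subset\mathbf R^{2k+2}$. The affine manifold $N\times T^{2k+3}$ retracts onto $N$, and $N$ retracts onto $W$ by folding. ⋄

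**Corollary 5.4.**
*Let $d\ge5$. The manifolds $\Sigma\times T^{d+2}$, where $\Sigma$ runs through the homotopy $d$-spheres, all have affine structures with the same holonomy group. They are homeomorphic to each other. Two of them are diffeomorphic only if the homotopy spheres are diffeomorphic.*

Proof. Homotopy spheres are stably parallelizable ([KM, Theorem 3.1]), so Theorem 4.1 applies. By Smale's theorem they are homeomorphic to $S^d$.

The last claim is standard, and we recall the argument. Suppose that $\Sigma\times T^k$ is diffeomorphic to $\Sigma'\times T^k$, with $k\ge1$. After composing with an automorphism of $T^k$, we may assume that the diffeomorphism induces the identity on $\mathbf Z^k$. It then lifts to a diffeomorphism
$$\Sigma\times T^{k-1}\times\mathbf R\to\Sigma'\times T^{k-1}\times\mathbf R .$$
The region between a slice of the first product and a distant slice of the second one is an $h$-cobordism. The Whitehead group of $\mathbf Z^{k-1}$ vanishes ([BHS]). By the $s$-cobordism theorem, $\Sigma\times T^{k-1}$ is diffeomorphic to $\Sigma'\times T^{k-1}$. We conclude by induction on $k$. ⋄

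## III. Two further applications.

### 6. Complex affine structures.

A complex affine structure is an atlas with values in $\mathbf C^n$ whose transition maps are complex affine. In particular, it is a complex structure. We will obtain one by adding imaginary parts to the coordinates on $V$. The holonomy from Section 4 preserves no lattice in $V$, so we cannot simply divide by translations in the new directions. This is repaired by perturbing $\mathfrak a$ and adding one complex coordinate.

**Theorem 6.1.**
*For every $d$ there exists a $T^{2d+4}$-bundle $S$ over $T^{d+2}$ with the following property. For every closed connected stably parallelizable $d$-manifold $N$, the product $N\times S$ has a complex affine structure, of complex dimension $2d+3$.*

Proof. We first construct $S$, and then the developing map.

**The manifold $S$.** Choose a number field $K$ with exactly $2m$ real embeddings $\sigma_1,\dots,\sigma_{2m}$ and exactly one pair $\tau,\overline\tau$ of non-real embeddings. (Take a monic real polynomial of degree $2m+2$ with simple roots, exactly $2m$ of them real. By weak approximation, there is a nearby rational polynomial which is Eisenstein at $2$. Let $K$ be generated by a root of the latter.)

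Let $\mathcal O$ be the ring of integers of $K$, and put $\sigma=(\sigma_1,\dots,\sigma_{2m})\colon K\to V$. Then $(\sigma,\tau)$ embeds $\mathcal O$ as a lattice in $V\times\mathbf C$.

Let $U$ be the group of units of $\mathcal O$ which are positive under all the $\sigma_i$. Consider the homomorphism
$$\ell\colon U\to\mathfrak d,\qquad\ell(\xi)=\mathrm{diag}\bigl(\log\sigma_1(\xi),\dots,\log\sigma_{2m}(\xi)\bigr).$$
It is injective. It is the usual logarithmic embedding with exactly one archimedean place omitted. By Dirichlet's unit theorem, its image is a lattice in $\mathfrak d$.

Subspaces spanned by vectors of a given lattice are dense in the Grassmannian. By Fact 3.2, we can therefore choose a good subspace $\mathfrak a$ in which $\mathfrak a\cap\ell(U)$ is a lattice. Put $U'=\ell^{-1}(\mathfrak a)$ and $\Gamma=\mathcal O\rtimes U'$. An element $(\lambda,\xi)\in\Gamma$ acts on $\mathfrak a\times V\times\mathbf C$ by
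$$(a,y,w)\mapsto\bigl(a+\ell(\xi),\ \exp(\ell(\xi))\,y+\sigma(\lambda),\ \tau(\xi)w+\tau(\lambda)\bigr).$$
This action is free and properly discontinuous. We define $S$ as the quotient. It is a bundle over $\mathfrak a/\ell(U')=T^{d+2}$ with fibre $(V\times\mathbf C)/\mathcal O=T^{2d+4}$. None of these choices depends on $N$.

**The developing map.** Apply Lemma 3.3 to $N$ and $\mathfrak a$, with trivial $D$. The map
$$N\times\mathfrak a\times V\times\mathbf C\to(V\otimes\mathbf C)\times\mathbf C,\qquad(p,a,y,w)\mapsto\bigl(\mathrm{dev}(p,a)+\sqrt{-1}\,y,\ w\bigr)$$
is a local diffeomorphism. Let $\Gamma$ act trivially on $N$. By (3.2), this map intertwines the action of $(\lambda,\xi)$ with the complex affine transformation
$$(\zeta,w)\mapsto\bigl(\exp(\ell(\xi))\,\zeta+\sqrt{-1}\,\sigma(\lambda),\ \tau(\xi)w+\tau(\lambda)\bigr).$$
Thus it defines a complex affine structure on $N\times S$, of complex dimension $2m+1=2d+3$. ⋄

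Taking $N$ as in the proof of Corollary 5.2, we get the following.

**Corollary 6.2.**
*Every finitely presented group is a direct factor of the fundamental group of a compact complex affine manifold of complex dimension 11.*

### 7. Totally hyperbolic actions.

The actions considered in this section are the non-degenerate actions of toric degree zero studied in [ZM].

**Definition 7.1.**
An action of $\mathbf R^d$ on a connected $d$-manifold is *totally hyperbolic* if it is faithful and has the following local form. Near every point there are coordinates $(y_1,\dots,y_d)$, an integer $h\in\{0,\dots,d\}$ and a basis of $\mathbf R^d$ whose elements generate the vector fields
$$y_1\frac{\partial}{\partial y_1},\ \dots,\ y_h\frac{\partial}{\partial y_h},\quad\frac{\partial}{\partial y_{h+1}},\ \dots,\ \frac{\partial}{\partial y_d}.$$

**Theorem 7.2.**
*Every closed connected split $d$-manifold admits a totally hyperbolic action of $\mathbf R^d$. In particular, every closed connected 3-manifold does, and so does every homotopy sphere.*

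Proof. Let $X_i=\sin(2\pi x_i)\partial_i$ and $Y=\sum_iX_i$. The fields $X_i$ commute and are $D$-invariant. Let $f$ be given by Theorem 2.4, and let $\varphi_t$ be the flow of $Y$. The map
$$\widehat N\times\mathbf R\to\mathbf R^m,\qquad(p,t)\mapsto\varphi_t(f(p))$$
is a local diffeomorphism which takes $\partial/\partial t$ to $Y$. The pull-backs of the $X_i$ commute with $\partial/\partial t$, so they project to vector fields $W_i$ on $\widehat N$.

The $W_i$ commute, are $D$-invariant, and add up to zero. Since $\widehat N$ is compact, they generate an action of
$$B=\mathbf R^m/\mathbf R(1,\dots,1)\simeq\mathbf R^d .$$
This action descends to $N$.

**Local form.** Let $p\in\widehat N$ and $x^0=f(p)$. Since $Y(x^0)\ne0$, we have $X_l(x^0)\ne0$ for some $l$. The hyperplane $x_l=x_l^0$ is transverse to $Y$, and the $X_i$ with $i\ne l$ are tangent to it. Sliding along $Y$ identifies a neighbourhood of $p$ in $\widehat N$ with an open subset of this hyperplane. It takes $W_i$ to $X_i$ for all $i\ne l$, and these $d$ fields correspond to a basis of $B$.

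Each $X_i$ involves only the variable $x_i$. If $X_i(x^0)\ne0$, we can change this variable so that $X_i=\partial/\partial y_i$. If $X_i(x^0)=0$, we put $y_i=\tan\pi(x_i-x_i^0)$, and then $X_i=\pm2\pi y_i\,\partial/\partial y_i$. After rescaling and reordering the basis, this is the required form.

**Faithfulness.** By the local form, the orbit of $p$ is open if and only if no $X_i$ vanishes at $f(p)$, and such points are dense. On the union of the open orbits define a map $\kappa$ to $B$ by
$$\kappa(p)=\Bigl[\frac1{2\pi}\bigl(\log|\tan\pi f_1(p)|,\ \dots,\ \log|\tan\pi f_m(p)|\bigr)\Bigr].$$
The derivative of $\frac1{2\pi}\log|\tan\pi x_i|$ along $X_i$ equals $1$. Also, $f_*W_i$ differs from $X_i$ by a multiple of $Y$. Hence $d\kappa(W_i)=[e_i]$, that is, $\kappa(\beta\cdot p)=\kappa(p)+\beta$ for $\beta\in B$.

The map $\kappa$ is $D$-invariant, so it descends to $N$. It follows that $B$ acts freely on its open orbits in $N$. ⋄
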